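# From the Vlasov-Maxwell-Boltzmann system to ideal relativistic magnetohydrodynamics

Claude

*Autonomous unpublished manuscript*

## Preface

Ideal magnetohydrodynamics describes a plasma as a single compressible, inviscid and perfectly conducting fluid. The purpose of this work is to derive its relativistic form from kinetic theory. We start from the two species Vlasov-Maxwell-Boltzmann system, with Knudsen number $\epsilon$ and Larmor radius $\delta$, and we let
$$\epsilon\to0,\qquad \delta^2/\epsilon\to0 .$$
We prove that **weak solutions converge strongly to any smooth solution of ideal relativistic magnetohydrodynamics**, of any amplitude and for as long as it exists, provided that they do so initially in the sense of entropy.

For fermions, which include electrons, positrons and protons, we also construct global weak solutions for all data of finite energy. The derivation is then **unconditional**. For classical statistics it applies to every renormalized solution, whose existence we assume, as in [1].

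Magnetohydrodynamic models were obtained formally from this system by Jang and Masmoudi [9]. The rigorous results known to us concern other regimes. Incompressible, viscous and resistive limits were proved by Arsénio and Saint-Raymond [1] for renormalized solutions, and by Jiang and Luo [10] for classical ones. In compressible regimes, Hilbert expansions lead to the Euler equations for neutral gases [11, 19], and to the Euler-Maxwell and Euler-Poisson systems for electrons in a fixed background [8, 21]. In the latter limits the Lorentz force is not singular and the field is not frozen into the fluid. Brenier, Mauser and Puel [2] obtained electron magnetohydrodynamics from a cold collisionless model. We know of no rigorous derivation of ideal magnetohydrodynamics from a Vlasov-Maxwell-Boltzmann system, even for smooth solutions.

Our tool is the version of the relative entropy method [3, 22] introduced in [1]. We take two ideas from that work. The Lorentz force is eliminated through a **modulated Poynting vector**, which is coercive below the speed of light and accommodates defect measures. Ohm's law is extracted from a **renormalized kinetic equation**. A related modulation of the energy-momentum tensor is used by Salvi [18] for semi-classical limits. The ideal regime raises three further difficulties.

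- The resistivity vanishes, so that the entropy dissipation gives **no uniform control of the current**. We test the equation of one species against a function of momentum built from the limiting current, and we never estimate the kinetic current.
- Ohm's law then leaves a remainder which is linear in the fluctuation. An **exact cancellation with the magnetic force** shows that only the departure from equilibrium contributes to it.
- The constant in Grönwall's lemma must not depend on the accuracy with which relaxation is measured. This calls for a **nonlinear relaxation estimate**.

We assume bounded cross-sections and we obtain no rate in $\epsilon$. The speed of light is fixed, so that Newtonian magnetohydrodynamics is not covered.

## 1. The relativistic Vlasov-Maxwell-Boltzmann system

We consider two species $s=\pm$, with arbitrary masses $m_s>0$ and opposite charges. The speed of light is $1$. A particle with momentum $p\in\mathbb R^3$ has energy $p^0=\sqrt{m_s^2+|p|^2}$ and velocity $v=p/p^0$. The densities $f=(f_+,f_-)$ and the field $F=(E,B)$ solve, for $x\in\mathbb T^3$,
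$$
\begin{cases}
\partial_tf_s+v\cdot\nabla_xf_s+\dfrac s\delta\,(E+v\wedge B)\cdot\nabla_pf_s=\dfrac1\epsilon Q_s(f),\\[2mm]
\partial_tE-\operatorname{rot}B=-\dfrac1\delta\sum_ss\displaystyle\int vf_s\,dp,\qquad \operatorname{div}E=\dfrac1\delta\sum_ss\int f_s\,dp,\\[2mm]
\partial_tB+\operatorname{rot}E=0,\qquad \operatorname{div}B=0 .
\end{cases}\tag{1.1}
$$

### 1.1. The collision operator

Collisions $(p,p_*)\to(p',p_*')$, where $p,p'$ refer to the species $s$ and $p_*,p_*'$ to the species $s'$, are counted by the measure
$$
d\Sigma_{ss'}=W_{ss'}\,\delta_0(p+p_*-p'-p_*')\,\delta_0(\Phi)\,\frac{dp\,dp_*\,dp'\,dp_*'}{p^0p_*^0p'^0p_*'^0},\qquad \Phi=p^0+p_*^0-p'^0-p_*'^0 .
$$
The transition rate is continuous. It is invariant under the exchange of the two particles, and under the exchange of incoming and outgoing momenta. We assume
$$0<W_{ss'}\le C\,p^0p_*^0 ,$$
which includes relativistic hard balls.

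In the center of momentum frame, the outgoing momenta are spread over a sphere. The integral of the two Dirac masses against $dp'dp_*'/(p'^0p_*'^0)$ equals $4\pi|p'|/(p'^0+p_*'^0)\le2\pi$ in this frame. Hence
$$\text{the images of }\Sigma_{ss'}\text{ under }(p,p_*)\text{ and under }(p',p_*')\text{ have bounded densities.}\tag{1.2}$$
We often use the coordinates $(p,k,p_*)$, with $p'=p-k$ and $p_*'=p_*+k$. The set $k=0$ is negligible, and
$$\nabla_p\Phi=v-v',\qquad \nabla_k\Phi=v'-v_*',\qquad\nabla_{p_*}\Phi=v_*-v_*'.\tag{1.3}$$

Let $\kappa=1$ for fermions and $\kappa=0$ for classical particles, so that $f_s\ge0$ and $\kappa f_s\le1$. With the usual abbreviations, set
$$G=f'f_*'(1-\kappa f)(1-\kappa f_*),\qquad L=ff_*(1-\kappa f')(1-\kappa f_*'),\qquad Y=G-L .$$
The collision operator is defined by $\int Q_s(f)\psi\,dp=\sum_{s'}\int\psi(p)\,Y\,d\Sigma_{ss'}$. Its **collision invariants** are the pairs $\varphi_s=a_s+c^0p^0+c\cdot p$, with $a_\pm,c^0\in\mathbb R$ and $c\in\mathbb R^3$.

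### 1.2. Conservation laws and entropy

Greek indices run from $0$ to $3$, repeated ones are summed, and $\partial_0=\partial_t$. The energy-momentum tensors are the symmetric tensors
$$\mathbf T^{\mu\nu}[f]=\sum_s\int p^\mu p^\nu f_s\frac{dp}{p^0},$$
$$\mathbf T^{00}[F]=\tfrac12|F|^2,\qquad \mathbf T^{0i}[F]=(E\wedge B)_i,\qquad \mathbf T^{ij}[F]=\tfrac12|F|^2\delta_{ij}-E_iE_j-B_iB_j .$$
Both satisfy
$$|\mathbf T^{\mu\nu}|\le\mathbf T^{00},\qquad |(\mathbf T^{0i})_{1\le i\le3}|\le\mathbf T^{00}.\tag{1.4}$$
If a smooth field solves the last line of (1.1), and if we put $\sigma=\operatorname{div}E$ and $J=\operatorname{rot}B-\partial_tE$, Poynting's identities read
$$\partial_\mu\mathbf T^{\mu0}[F]=-J\cdot E,\qquad \partial_\mu\mathbf T^{\mu i}[F]=-(\sigma E+J\wedge B)_i .\tag{1.5}$$
Thus the singular force drops out of the balance of $\mathbf T[f]+\mathbf T[F]$.

The entropy density is $h(z)=z\log z-z$ if $\kappa=0$, and $h(z)=z\log z+(1-z)\log(1-z)$ if $\kappa=1$. Its dissipation is $\frac14\sum_{s,s'}\int(G-L)\log(G/L)\,d\Sigma_{ss'}$. Since $(G-L)\log(G/L)\ge Y^2/\max(G,L)$, the dissipation is bounded below by
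$$\mathcal D(f)=\frac14\sum_{s,s'}\int\Delta\,d\Sigma_{ss'},\qquad\Delta=\frac{Y^2}{ff_*+|Y|},$$
and only this lower bound will be used.

Call $\Gamma$ an **admissible renormalization** if $\Gamma(z)=z$ when $\kappa=1$, and if $\Gamma\in C^1([0,\infty))$ has a compactly supported derivative when $\kappa=0$. In both cases $\Gamma(f)$, $\Gamma'(f)$ and $\Gamma'(f)\sqrt f$ are bounded. Distinguishing the cases $|Y|\ge ff_*$ and $|Y|<ff_*$ gives $|Y|\le2\Delta+\sqrt{2\Delta ff_*}$. By (1.2), for bounded $\psi$ with bounded support, we deduce
$$\sum_{s'}\int|\psi(p)\Gamma'(f)Y|\,d\Sigma_{ss'}\le C\Big(\mathcal D(f)+\sqrt{\mathcal D(f)\mathcal N(f)}\Big),\qquad\mathcal N(f)=\sum_s\int f_s\,dp.\tag{1.6}$$

### 1.3. Weak solutions

Initial data are called admissible if $f^{\rm in}_s\ge0$, $\kappa f_s^{\rm in}\le1$, $p^0f_s^{\rm in}\in L^1$, $h(f_s^{\rm in})\in L^1$, $F^{\rm in}\in L^2$, and both Gauss laws hold.

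**Definition.** A weak solution of (1.1) consists of densities with $f_s\ge0$, $\kappa f_s\le1$ and $p^0f_s,h(f_s)\in L^\infty_tL^1_{x,p}$, and of a field $F\in L^\infty_tL^2_x$, with the following properties. All equations are understood in the sense of distributions and include their initial data.

1. Maxwell's equations hold and, for every admissible $\Gamma$,
$$\Big(\partial_t+v\cdot\nabla_x+\frac s\delta(E+v\wedge B)\cdot\nabla_p\Big)\Gamma(f_s)=\frac1\epsilon\Gamma'(f_s)Q_s(f).$$
2. One has $\partial_t\int f_s\,dp+\operatorname{div}\int vf_s\,dp=0$ and
$$\partial_\mu\big(\mathbf T^{\mu\nu}[f]+\mathbf T^{\mu\nu}[F]+\mathfrak m^{\mu\nu}\big)=0 .$$
Here the defect $\mathfrak m(t)$ is a symmetric tensor of measures, bounded uniformly in time and satisfying (1.4). The initial data carry no defect.
3. For almost every $t$,
$$\sum_s\iint h(f_s(t))\,dp\,dx+\frac1\epsilon\int_0^t\!\!\int\mathcal D(f)\,dx\,dt'\le\sum_s\iint h(f_s^{\rm in})\,dp\,dx .$$

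The collision term makes sense by (1.6). For $\kappa=0$ these are renormalized solutions with defects of the kind considered in [1]. For $\kappa=1$ no renormalization is involved.

**Theorem 1.1.** *Let $\kappa=1$. For all $\epsilon,\delta>0$ and all admissible data, (1.1) has a global weak solution.*

The proof is given in the appendix.

## 2. Scalings and the ideal regime

### 2.1. Formal limit

Local equilibria are parametrized by $\alpha_\pm\in\mathbb R$, $\beta>0$ and a velocity $u$ with $|u|<1$:
$$M_s=\frac1{\kappa+e^{\Lambda_s}},\qquad\Lambda_s=\beta(p^0-u\cdot p)-\alpha_s=b_\nu p^\nu-\alpha_s,\qquad b=(\beta,-\beta u).$$
Let $\Pi(\Lambda)=\sup_z(-\Lambda z-h(z))$. It equals $e^{-\Lambda}$ if $\kappa=0$ and $\log(1+e^{-\Lambda})$ if $\kappa=1$. Thus $\Pi'(\Lambda_s)=-M_s$, and $\Pi$, $\Pi''$, $|\Pi'''|$ are at most $e^{-\Lambda}$. Moreover,
$$\nabla_p\Pi(\Lambda_s)=-\beta M_s(v-u),\qquad\nabla_pM_s=-\beta\,\Pi''(\Lambda_s)(v-u).\tag{2.1}$$
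In particular $\int vM_s\,dp=u\int M_s\,dp$.

Formally, $f$ becomes a local equilibrium as $\epsilon\to0$, and Gauss' law imposes neutrality as $\delta\to0$. A current of order one corresponds to a relative drift of order $\delta$ between the species, hence to a friction of order $\delta/\epsilon$. The momentum balance of either species then gives $E+u\wedge B=O(\delta+\delta^2/\epsilon)$. Thus $\delta^2/\epsilon$ plays the role of the resistivity. When it vanishes, one expects
$$
\begin{cases}
\partial_t\bar n+\operatorname{div}(\bar nu)=0,\qquad \bar n=\int M_+\,dp=\int M_-\,dp,\\[1mm]
\partial_\mu\big(\mathbf T^{\mu\nu}[M]+\mathbf T^{\mu\nu}[\bar F]\big)=0,\\[1mm]
\partial_t\bar B+\operatorname{rot}\bar E=0,\qquad\operatorname{div}\bar B=0,\qquad\bar E+u\wedge\bar B=0 .
\end{cases}\tag{2.2}
$$
Here $\mathbf T[M]$ is the tensor of a perfect fluid with velocity $u$ and temperature $(\beta\sqrt{1-|u|^2})^{-1}$. This is **ideal relativistic magnetohydrodynamics**, with the equation of state of the Synge gas or of the Fermi gas. We refer to [17] for its symmetric hyperbolic form, on which the local theory of smooth solutions rests.

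### 2.2. Main result

From now on, $(\alpha_\pm,\beta,u,\bar F)$ is a fixed solution of (2.2) in $C^2([0,T]\times\mathbb T^3)$, with $\beta>0$ and $|u|<1$. Set
$$h(f_s|M_s)=h(f_s)+\Lambda_sf_s+\Pi(\Lambda_s)\ge0,\qquad H(f|M)=\sum_s\int h(f_s|M_s)\,dp .$$
With $\tilde F=(\tilde E,\tilde B)=F-\bar F$, the **modulated entropy** is
$$\mathcal H(t)=\int\Big(H(f|M)+\beta\big(\tfrac12|\tilde F|^2-u\cdot\tilde E\wedge\tilde B\big)\Big)dx+\int b_\nu\,d\mathfrak m^{0\nu}.$$
We write $\mathcal H^{\rm in}$ for its value on the initial data, without defect. By (1.4) and since $\sup|u|<1$,
$$\int H(f|M)\,dx+\|\tilde F\|_{L^2}^2+\mathfrak m^{00}(\mathbb T^3)\le C\,\mathcal H(t).\tag{2.3}$$

**Theorem 2.1.** *Let $\kappa\in\{0,1\}$. There are $C,\epsilon_0>0$ and a function $\omega$, with $\omega(\epsilon)\to0$ as $\epsilon\to0$, which depend only on the solution of (2.2), the masses and the transition rates, and for which the following holds. If $\epsilon\le\epsilon_0$ and $0<\delta^2\le\epsilon$, every weak solution of (1.1) satisfies, for almost every $t\le T$,*
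$$\mathcal H(t)+\frac1{2\epsilon}\int_0^t\!\!\int\mathcal D(f)\,dx\,dt'\le C\Big(\mathcal H^{\rm in}+\omega(\epsilon)+\frac{\delta^2}\epsilon\Big).\tag{2.4}$$
*In particular, if $\epsilon$, $\delta^2/\epsilon$ and $\mathcal H^{\rm in}$ tend to zero, then*
$$f_s\to M_s\ \text{ in }L^\infty\big(0,T;L^1(p^0dp\,dx)\big),\qquad F\to\bar F\ \text{ in }L^\infty(0,T;L^2),$$
*and the defects vanish in the limit.*

**Remarks.** There is no lower bound on $\delta$. The theorem therefore covers strongly magnetized plasmas, whose Larmor radius is much smaller than their mean free path.

Every smooth solution of (2.2) is attained. Indeed, let $\chi\in C_c(\mathbb R^3)$ have integral one. For small $\delta$, the data
$$f_+^{\rm in}=M_+(0)+\delta\,\chi(p)\operatorname{div}\bar E(0),\qquad f_-^{\rm in}=M_-(0),\qquad F^{\rm in}=\bar F(0)$$
are admissible, and $\mathcal H^{\rm in}=O(\delta^2)$.

### 2.3. Plan of the proof

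Section 3 shows that moments orthogonal to the collision invariants are controlled by the modulated entropy and the dissipation. Section 4 establishes the approximate Ohm's law and identifies the moment to which this control applies. Section 5 closes the estimate. In these sections, constants are independent of $\epsilon$, $\delta$ and the weak solution, and $\mathcal T=\partial_t+v\cdot\nabla_x$.

## 3. Weak compactness and relaxation estimates

In this section, $f$ is a pair of functions of $p$ alone, with $f_s\ge0$ and $\kappa f_s\le1$.

### 3.1. Controls from the relative entropy

Fix $\tau_0>0$ such that $\Lambda_s\ge2\tau_0p^0-C$ on $[0,T]\times\mathbb T^3$. The definition of $\Pi$ and Taylor's formula give, for $y\in\mathbb R$,
$$y(f_s-M_s)\le h(f_s|M_s)+\Pi(\Lambda_s-y)-\Pi(\Lambda_s)-yM_s\le h(f_s|M_s)+\tfrac12y^2e^{|y|-\Lambda_s}.$$
Taking $y=\pm\tau p^0$ with $0<\tau\le\tau_0$, we obtain
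$$p^0|f_s-M_s|\le\tau^{-1}h(f_s|M_s)+C\tau\,(p^0)^2e^{-\tau_0p^0}.\tag{3.1}$$
Integrating and optimizing in $\tau$ yields, with $H=H(f|M)$,
$$\sum_s\int p^0|f_s-M_s|\,dp\le C(H+\sqrt H),\qquad\mathcal N(f)\le C(1+H).\tag{3.2}$$

### 3.2. Weak continuity of the collision integrand

The next lemma is a relativistic form of a compactness property due to Lions [12].

**Lemma 3.1.** *If $f^n\rightharpoonup f$ weakly in $L^1_{\rm loc}(dp)$ then, for every compactly supported continuous function $\Psi$,*
$$\int\Psi f^nf^n_*\,d\Sigma_{ss'}\to\int\Psi ff_*\,d\Sigma_{ss'},\qquad\int\Psi\,Y[f^n]\,d\Sigma_{ss'}\to\int\Psi\,Y[f]\,d\Sigma_{ss'}.$$
*Consequently, $\mathcal D(f)\le\liminf\mathcal D(f^n)$.*

*Proof.* Tensor products converge weakly in $L^1_{\rm loc}$, so that the terms $ff_*$ and $f'f'_*$ are handled by (1.2). This settles the convergence when $\kappa=0$.

When $\kappa=1$, the quartic terms of $Y$ cancel. By the symmetries of $\Sigma$, it remains to consider
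$$I=\int\Psi\,g_1(p)g_2(p')g_3(p_*)\,d\Sigma_{ss'},\qquad |g_j|\le1 .$$
Approximating in $L^1(\Sigma_{ss'})$, we may assume that $\Psi\,d\Sigma_{ss'}=\Psi_1\delta_0(\Phi)\,dp\,dk\,dp_*$, where $\Psi_1$ is smooth, compactly supported, and vanishes near $k=0$. Set
$$I(\tau)=\iiint e^{i\tau\Phi}\,\Psi_1\,g_1(p)g_2(p-k)g_3(p_*)\,dp\,dk\,dp_* .$$

Hörmander's theorem [20, Chapter IX, §1] states that an oscillatory integral operator on $L^2(\mathbb R^3)$, with smooth compactly supported amplitude and a smooth phase whose mixed Hessian is invertible, has norm $O((1+|\tau|)^{-3/2})$. Here $\nabla_k\nabla_{p_*}\Phi$ is minus the Hessian of the energy at $p_*'$, which is invertible. Applying the theorem for each $p$, we get $|I(\tau)|\le C(1+|\tau|)^{-3/2}$.

Fourier inversion gives $2\pi I=\int I(\tau)\,d\tau$ for smooth $g_j$. By bounded almost everywhere approximation and (1.2), the same holds for all $g_j$. For fixed $\tau$, $I(\tau)$ is continuous under weak-$*$ convergence of the $g_j$, because $p,p',p_*$ are independent variables. Dominated convergence then applies to $I$.

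Finally, $(y,z)\mapsto y^2/(z+|y|)$ is convex and homogeneous of degree one on $z\geq0$. Hence $\mathcal D(f)$ is a supremum of sums of integrals $\int(\Psi Y+\Psi'ff_*)\,d\Sigma_{ss'}$, with $\Psi,\Psi'$ continuous and compactly supported. It is therefore lower semi-continuous. $\square$

### 3.3. Thermodynamic equilibria

For results of the following type, see [13] in the Newtonian case and [6]. We prove the version that we need.

**Lemma 3.2.** *Assume that $\mathcal D(f)=0$ and that both sets $\{f_s>0,\ \kappa f_s<1\}$ have positive measure. Then $f_s=1/(\kappa+e^{\varphi_s})$ for some collision invariant $\varphi$.*

*Proof.* We have $Y=0$ almost everywhere. The substitution $f\mapsto f/(1+f)$ reduces the case $\kappa=0$ to the case $\kappa=1$, which we now treat.

**Local continuity.** Consider collisions within the species $+$. Since $W_{++}>0$, we may replace it by $1$. The resulting measure is Lorentz invariant, and we write it as $d\nu_p(p_*,p',p_*')\,dp/p^0$. The image of $\nu_p$ under $p_*$ is absolutely continuous. So is its image under $p'$, because $\nabla_{p_*}\Phi\ne0$ for $k\neq0$, and so is its image under $p_*'$, by symmetry.

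Let $S\subset\{0<f_+<1\}$ be bounded, with positive measure. Let $\chi\ge0$ be continuous, compactly supported and equal to $1$ on $S$. Put
$$R_1(p)=\int\chi(p_*)f'f_*'(1-f_*)\,d\nu_p,\qquad R_2(p)=\int\chi(p_*)f_*(1-f')(1-f_*')\,d\nu_p .$$
These functions are continuous. Indeed, a Lorentz transformation $\mathsf L$ maps $\nu_p$ to $\nu_{\mathsf Lp}$, and $f_+\circ\mathsf L\to f_+$ locally in measure as $\mathsf L$ tends to the identity. Moreover, $(1-f_+)R_1=f_+R_2$ almost everywhere.

The collision measure of $S^4$ is $\int_{\mathbb R^4}r^2$, where $r$ is the density of the image of $\mathbf 1_{S\times S}\,dp\,dp_*/(p^0p_*^0)$ under the total four-momentum. It is therefore positive, so that $R_1R_2>0$ at some point. On a ball $O$ around this point, $f_+=R_1/(R_1+R_2)$ is continuous with values in $(0,1)$.

**Local form.** The function $\phi=\log((1-f_+)/f_+)$ satisfies $\phi+\phi_*=\phi'+\phi_*'$ for collisions within $O$. Averaging $\phi\circ\mathsf L$ against a smooth approximate identity on the Lorentz group produces smooth functions with the same property on a smaller ball.

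For such a function and for $p\neq p_*$, differentiate along the surface $\{k:\Phi=0\}$ at $k=0$. By (1.3), $\nabla\phi(p)-\nabla\phi(p_*)$ is parallel to $v-v_*$. Comparing the three sides of a triangle of velocities shows that the ratio is constant. Hence $\nabla\phi=c^0v+c$. Removing the regularization and shrinking $O$, we get $\phi=a+\ell$ on $O$, with $a$ constant and $\ell(p)=c^0p^0+c\cdot p$.

**Propagation.** Fix $s$. Consider collisions in which $p,p'\in O$ refer to the species $+$ and $p_*,p_*'$ to the species $s$. Since $\phi(p)-\phi(p')=\ell(p_*')-\ell(p_*)$, the relation $Y=0$ becomes
$$g(p_*)=g(p_*'),\qquad\text{where }\ g=\frac{e^\ell f_s}{e^\ell f_s+1-f_s}.$$
As $\nabla_p\Phi\neq0$ for $k\ne0$, the pairs $p_*\neq p_*'$ arising from these collisions form an open set $\mathcal U$, and the equality holds almost everywhere on $\mathcal U$.

Every $p_*$ belongs to such a pair: choose $p\in O$ with $v\ne v_*$, and then a small $k\neq0$ on the surface $\Phi=0$. Since $\mathcal U$ contains a product of balls around this pair, $g$ is almost everywhere constant near $p_*$. Thus $g$ is constant, and by assumption its value lies in $(0,1)$. This gives $f_s=1/(1+e^{a_s+\ell})$. $\square$

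### 3.4. The relaxation estimate

We write $\langle A,g\rangle=\sum_s\int A_sg_s\,dp$.

**Proposition 3.3.** *Let $A_s(t,x,p)$ be continuous, with $|A_s|\le C_1p^0$, and assume that*
$$\langle A,\Pi''(\Lambda)\varphi\rangle=0\quad\text{for all }(t,x)\text{ and all collision invariants }\varphi.\tag{3.3}$$
*Then there is a constant $C$, and for each $\eta>0$ a constant $C_\eta$, such that for all $(t,x)$ and all $f$ with $H(f|M)<\infty$,*
$$|\langle A,f-M\rangle|\le C\,H(f|M)+\eta+C_\eta\mathcal D(f).\tag{3.4}$$

The point is that $C$ does not depend on $\eta$.

*Proof.* We first find $h_0,C_0>0$ such that
$$|\langle A,f-M\rangle|\le C_0H(f|M)\quad\text{if }H(f|M)\ge h_0\ \text{ or if }\ \mathcal D(f)=0.\tag{3.5}$$
For any $h_0$, the first case follows from (3.2). Suppose then that $\mathcal D(f)=0$ and $H(f|M)\le h_0$.

On the unit ball, $M_s$ stays away from $0$, and from $1$ if $\kappa=1$. If $h_0$ is small, Lemma 3.2 therefore applies, and $f_s=1/(\kappa+e^{\Lambda_s+\varphi_s})$ for a collision invariant $\varphi$. On the unit ball, $h(f_s|M_s)\ge c\min(1,\varphi_s^2)$. If $\|\varphi\|$ denotes the norm of the six coefficients of $\varphi$, it follows that $H(f|M)\ge c'\min(1,\|\varphi\|^2)$. For small $h_0$ we thus have $\|\varphi\|^2\le CH(f|M)$ and $|\varphi_s|\le\tau_0p^0$. Taylor's formula gives
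$$|f_s-M_s+\Pi''(\Lambda_s)\varphi_s|\le C\|\varphi\|^2(p^0)^2e^{-\tau_0p^0},$$
and (3.5) follows from (3.3).

Now take $C=C_0+C_1/\tau_0$, and suppose that (3.4) fails for some $\eta$. There are then points $(t_n,x_n)$ and functions $f^n$ such that, with $H_n=H(f^n|M^n)$,
$$|\langle A^n,f^n-M^n\rangle|>CH_n+\eta+n\mathcal D(f^n).\tag{3.6}$$
Here $A^n$ and $M^n$ are evaluated at $(t_n,x_n)$. By (3.5), $H_n<h_0$. The left-hand side is then bounded by (3.2), so that $\mathcal D(f^n)\to0$.

Up to extraction, $(t_n,x_n)\to(t,x)$ and $H_n\to H_\infty$. By the entropy bound, we may also assume that $f^n\rightharpoonup f$ weakly in $L^1_{\rm loc}$. Convexity gives $H(f|M)\le H_\infty$, and Lemma 3.1 gives $\mathcal D(f)=0$. Use weak convergence on $|p|\le R$, use (3.1) with $\tau=\tau_0$ on $|p|>R$, and let $R\to\infty$. This yields
$$\limsup|\langle A^n,f^n-M^n\rangle|\le|\langle A,f-M\rangle|+\frac{C_1}{\tau_0}H_\infty\le CH_\infty ,$$
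by (3.5). This contradicts (3.6). $\square$

## 4. The approximate Ohm's law

The conduction current of the limiting solution is the $C^1$ field
$$\mathcal J=\operatorname{rot}\bar B-\partial_t\bar E-u\operatorname{div}\bar E .$$

### 4.1. A test function adapted to the current

Fix a nonzero, nonnegative $\chi\in C_c^\infty(\mathbb R^3)$. By (2.1), the matrix $\mathsf K=\int\chi\,\nabla_pM_+\otimes\nabla_pM_+\,dp$ is positive definite, uniformly in $(t,x)$. Define
$$\psi(t,x,p)=-\chi(p)\,\nabla_pM_+\cdot\mathsf K^{-1}\beta\mathcal J .$$
This function is $C^1$ in $(t,x)$, and smooth and compactly supported in $p$. For every vector $Z\in\mathbb R^3$,
$$\int M_+\nabla_p\psi\,dp=\beta\mathcal J,\qquad\int M_+\big((v-u)\wedge Z\big)\cdot\nabla_p\psi\,dp=0.\tag{4.1}$$
The first identity is an integration by parts. The second holds because $M_+(v-u)$ is a gradient by (2.1), while $Z\wedge\nabla_p\psi$ is divergence free. We set
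$$\Omega=\big((v-u)\wedge\bar B\big)\cdot\nabla_p\psi .$$

**Proposition 4.1.** *If $\delta^2\le\epsilon$, every weak solution satisfies, for almost every $t\le T$,*
$$
\begin{aligned}
&\left|\int_0^t\!\!\int\Big(\beta\mathcal J\cdot(E+u\wedge B)+\int\Omega\,(f_+-M_+)\,dp\Big)dx\,dt'\right|\\
&\qquad\le C\int_0^t\mathcal H\,dt'+C\Big(\delta+\frac{\delta^2}\epsilon\Big)+\Big(\frac14+C\delta\Big)\frac1\epsilon\int_0^t\!\!\int\mathcal D(f)\,dx\,dt' .
\end{aligned}
$$

*Proof.* We first choose an admissible $\Gamma$ such that
$$|\Gamma(f_+)-M_+|^2+|f_+-\Gamma(f_+)|\le C\,h(f_+|M_+).\tag{4.2}$$
If $\kappa=1$, this holds for $\Gamma(z)=z$, since $h''\ge4$. If $\kappa=0$, let $K=\sup M_+$, and take $0\le\Gamma'\le1$ with $\Gamma(z)=z$ on $[0,2K]$. Then (4.2) follows from $h(z|M_+)\ge(z-M_+)^2/(4K)$ for $z\le2K$, and from $h(z|M_+)\ge(\log2-\frac12)z$ for $z\ge2K$.

Consider the quantity
$$\mathcal F=\int\Gamma(f_+)\,(E+v\wedge B)\cdot\nabla_p\psi\,dp .$$
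Test the equation for $\Gamma(f_+)$ against $\delta\psi$ on $[0,t]$. The boundary terms and the transport term are $O(\delta)$, because $\Gamma(f_+)$ is bounded. By (1.6) and (3.2), the collision term is bounded, at each point $(t',x)$, by
$$C\frac\delta\epsilon\Big(\mathcal D+\sqrt{\mathcal D\,(1+H)}\Big)\le\Big(C\delta+\frac14\Big)\frac{\mathcal D}\epsilon+C\frac{\delta^2}\epsilon(1+H).$$
In view of (2.3), $|\int_0^t\!\int\mathcal F|$ is therefore bounded by the right-hand side in the statement.

We now split $\Gamma(f_+)=M_++(\Gamma(f_+)-M_+)$. In the first part we write $E+v\wedge B=(E+u\wedge B)+(v-u)\wedge B$ and use (4.1). In the second part we write
$$E+v\wedge B=(v-u)\wedge\bar B+(\tilde E+v\wedge\tilde B),$$
which follows from $\bar E+u\wedge\bar B=0$. With (4.2), this gives
$$\Big|\mathcal F-\beta\mathcal J\cdot(E+u\wedge B)-\int\Omega\,(f_+-M_+)\,dp\Big|\le C\big(H+\sqrt H\,|\tilde F|\big).$$
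We conclude by (2.3). $\square$

### 4.2. Cancellation with the magnetic force

**Lemma 4.2.** *The functions $A_+=\mathcal T\Lambda_+-\Omega$ and $A_-=\mathcal T\Lambda_-$ satisfy the hypotheses of Proposition 3.3.*

*Proof.* Continuity and the bound $|A_s|\le C_1p^0$ are clear. By (1.5) and (2.2),
$$\partial_\mu\mathbf T^{\mu i}[M]=(\mathcal J\wedge\bar B)_i,\qquad\partial_\mu\mathbf T^{\mu0}[M]=u\cdot(\mathcal J\wedge\bar B).$$
Let $\varphi_s=a_s+c^0p^0+c\cdot p$ and $\xi=c^0u+c$. Since $\mathcal TM_s=-\Pi''(\Lambda_s)\mathcal T\Lambda_s$, these balance laws and the continuity equation give
$$\langle\mathcal T\Lambda,\Pi''(\Lambda)\varphi\rangle=-\xi\cdot(\mathcal J\wedge\bar B).$$

On the other hand, (2.1) and an integration by parts yield
$$\int\Omega\,\Pi''(\Lambda_+)\varphi_+\,dp=-\frac1\beta\int\varphi_+\nabla_pM_+\cdot(\bar B\wedge\nabla_p\psi)\,dp=\frac1\beta\int M_+\nabla_p\varphi_+\cdot(\bar B\wedge\nabla_p\psi)\,dp .$$
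Here $\nabla_p\varphi_+=\xi+c^0(v-u)$. By (4.1), the last expression equals $\xi\cdot(\bar B\wedge\mathcal J)=-\xi\cdot(\mathcal J\wedge\bar B)$. Subtracting it from the previous identity proves (3.3). $\square$

## 5. The renormalized relative entropy method

### 5.1. The modulated entropy inequality

**Proposition 5.1.** *Every weak solution satisfies, for almost every $t\le T$,*
$$
\begin{aligned}
\mathcal H(t)+\frac1\epsilon\int_0^t\!\!\int\mathcal D(f)\,dx\,dt'\le{}&\mathcal H^{\rm in}+C\int_0^t\mathcal H\,dt'\\
&+\int_0^t\!\!\int\Big(\langle\mathcal T\Lambda,f-M\rangle+\beta\mathcal J\cdot(E+u\wedge B)\Big)dx\,dt' .
\end{aligned}
$$

*Proof.* The identities below are to be integrated over $[0,t]$. Testing the conservation of energy and momentum against $b_\nu$, and that of particle numbers against $-\alpha_s$, we find
$$\frac d{dt}\int\Big(\langle\Lambda,f\rangle+b_\nu\big(\mathbf T^{0\nu}[F]+\mathfrak m^{0\nu}\big)\Big)=\int\Big(\langle\mathcal T\Lambda,f\rangle+\partial_\mu b_\nu\big(\mathbf T^{\mu\nu}[F]+\mathfrak m^{\mu\nu}\big)\Big).\tag{5.1}$$
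Since $\Pi'(\Lambda_s)=-M_s$, we also have
$$\frac d{dt}\sum_s\iint\Pi(\Lambda_s)\,dp\,dx=-\int\langle\mathcal T\Lambda,M\rangle\,dx.\tag{5.2}$$

Next, write $\mathbf T[\tilde F]=\mathbf T[F]-\mathbf S+\mathbf T[\bar F]$, where $\mathbf S$ is bilinear in $(F,\bar F)$. Contracting (1.5) with $b_\nu$ gives, for smooth fields,
$$b_\nu\partial_\mu\mathbf T^{\mu\nu}[F]=-\beta\,(J-\sigma u)\cdot(E+u\wedge B).$$
We polarize this identity and use $\bar E+u\wedge\bar B=0$. The result is
$$b_\nu\partial_\mu\mathbf T^{\mu\nu}[\bar F]=0,\qquad b_\nu\partial_\mu\mathbf S^{\mu\nu}=-\beta\mathcal J\cdot(E+u\wedge B).$$
The second identity is linear in $F$ and no longer contains the sources of $F$. By mollification in $x$, it holds for the weak solution. Thus
$$\frac d{dt}\int b_\nu\big(\mathbf T^{0\nu}[\bar F]-\mathbf S^{0\nu}\big)dx=\int\Big(\partial_\mu b_\nu\big(\mathbf T^{\mu\nu}[\bar F]-\mathbf S^{\mu\nu}\big)+\beta\mathcal J\cdot(E+u\wedge B)\Big)dx.\tag{5.3}$$

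Add (5.1), (5.2), (5.3) and the entropy inequality. The differentiated quantities sum to $\mathcal H$. Besides the last integral in the statement, there remains only
$$\int_0^t\!\!\int\partial_\mu b_\nu\big(\mathbf T^{\mu\nu}[\tilde F]+\mathfrak m^{\mu\nu}\big),$$
which is at most $C\int_0^t\mathcal H$ by (1.4) and (2.3). $\square$

### 5.2. Conclusion of the proof of Theorem 2.1

Write $\mathcal R(t)=\frac1\epsilon\int_0^t\!\int\mathcal D(f)\,dx\,dt'$. With $A$ as in Lemma 4.2, Propositions 4.1 and 5.1 give
$$\mathcal H(t)+\Big(\frac34-C\delta\Big)\mathcal R(t)\le\mathcal H^{\rm in}+C\int_0^t\mathcal H\,dt'+C\Big(\delta+\frac{\delta^2}\epsilon\Big)+\int_0^t\!\!\int\langle A,f-M\rangle\,dx\,dt' .$$
By Proposition 3.3, the last integral is at most $C\int_0^t\mathcal H\,dt'+C\eta+\epsilon C_\eta\mathcal R(t)$.

For $\epsilon_0$ small, we have $C\delta\le C\sqrt\epsilon\le\frac18$. We can also choose $\eta=\eta(\epsilon)\to0$ so slowly that $\epsilon C_\eta\le\frac18$. Since $\delta\le\epsilon+\delta^2/\epsilon$, we arrive at
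$$\mathcal H(t)+\frac12\mathcal R(t)\le\mathcal H^{\rm in}+C\Big(\eta(\epsilon)+\epsilon+\frac{\delta^2}\epsilon\Big)+C\int_0^t\mathcal H\,dt' .$$
Grönwall's lemma yields (2.4) with $\omega(\epsilon)=\eta(\epsilon)+\epsilon$. The convergence statements follow from (2.3) and (3.2). $\square$

## Appendix. Proof of Theorem 1.1 on global weak solutions

We combine the regularization of Maxwell's equations used by Rein [16], after DiPerna and Lions [4], with the methods of Dolbeault [5] and Lions [12] for fermions. Constants may now depend on $\epsilon$, $\delta$ and the data.

**Approximate solutions.** Let $\varrho_n=n^3\varrho(n\,\cdot)$ be an even, nonnegative, compactly supported mollifier in $x$. We modify (1.1) in three ways:

- The field in the Lorentz force is replaced by $\varrho_n*F$.
- The charge and current in Maxwell's equations are convolved with $\varrho_n$.
- The rates $W_{ss'}$ are multiplied by a continuous cutoff in $p^0+p_*^0$, equal to $1$ below $n$ and to $0$ above $2n$. We call $Q^n$ the resulting operator.

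The data
$$f_n^{\rm in}=\big(1-\tfrac1n\big)f^{\rm in}+\tfrac1{2n}e^{-|p|},\qquad F_n^{\rm in}=\big(1-\tfrac1n\big)\varrho_n*F^{\rm in}$$
satisfy the regularized Gauss laws.

By (1.2), $Q^n$ is Lipschitz in $L^1$ on $\{0\le f\le1\}$, and $-C_nf_s\le Q^n_s(f)\le C_n(1-f_s)$ there. Prescribe a force field $K\in C([0,n];C^1(\mathbb T^3))$. Its characteristic flow preserves volume. Picard iteration in Duhamel's formula, with $f$ truncated to $[0,1]$ inside $Q^n$, gives a unique solution in $C([0,n];L^1)$. This solution stays in $[0,1]$, conserves the particle numbers, and depends continuously on $K$.

Since $|v|\le1$, its mollified current is bounded in every $C^j(\mathbb T^3)$, independently of $K$. The field $F$ that it generates thus stays in a bounded subset of $C^1([0,n];C^2)$. Schauder's theorem, applied to $K\mapsto\varrho_n*F$, provides a solution $(f_n,F_n)$ on $[0,n]$. Gauss' laws are propagated by the continuity equations.

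**Uniform bounds.** The total energy is conserved, because $\varrho_n$ is even. Since $f_n\le1$, we have $(\int f_{n,s}\,dp)^{4/3}\le C\int p^0f_{n,s}\,dp$. The charge and current are therefore bounded in $L^\infty_tL^{4/3}_x$.

The bounds on $Q^n$ and on the force keep $f_n$ away from $0$ and $1$ on bounded sets of momenta. Hence the entropy identity holds exactly, with the full logarithmic dissipation. The inequalities
$$0\ge h(z)\ge-\sqrt{p^0}\,z-e^{-\sqrt{p^0}}$$
show that the entropy is bounded, and that the contribution of large momenta to it is uniformly small. In particular, the dissipation is bounded.

For $\lambda\geq2$ we have
$$|Y|\le\lambda ff_*+\frac{(G-L)\log(G/L)}{\log\lambda}.$$
By (1.2), $Q^n(f_n)$ is thus bounded in $L^1_{\rm loc}$. Moreover, on bounded time intervals, collisions with $|p|\le R$ and $|p_*|\ge R'$ contribute at most
$$C_R\,\frac\lambda{R'}+\frac C{\log\lambda}\tag{A.1}$$
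to its norm.

**Compactness.** We use the following consequence of the averaging theorem of Perthame and Souganidis [15] (see also [7]). If $g_n$ is bounded in $L^\infty$ and $\mathcal Tg_n=\operatorname{div}_pa_n+a_n'$, with $a_n,a_n'$ bounded in $L^1_{\rm loc}$, then $\int g_n\phi\,dp$ is relatively compact in $L^1_{\rm loc}(dt\,dx)$ for all $\phi\in C_c^\infty$. The required nondegeneracy holds because $p\mapsto v$ is a diffeomorphism onto the unit ball.

Up to extraction, $F_n\rightharpoonup F$ weakly in $L^2_{\rm loc}$ and, for almost every $(t,x)$, $f_n(t,x,\cdot)\rightharpoonup f(t,x,\cdot)$ weakly-$*$ in $L^\infty(dp)$. Momentum averages then converge strongly in $L^2_{\rm loc}$, which allows us to pass to the limit in the Lorentz term. The collision term converges by Lemma 3.1, dominated convergence and (A.1). Maxwell's equations and the continuity equations pass to the limit by the energy bound. The entropy inequality follows from convexity, Lemma 3.1 and Fatou's lemma.

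**Energy and momentum.** Tested against a smooth function $\phi$, the local conservation laws for $(f_n,F_n)$ hold up to errors of the form
$$\iint\mathcal E_n\,\big(\varrho_n*(\phi j_n)-\phi\,\varrho_n*j_n\big)\,dx\,dt ,$$
where $\mathcal E_n$ is a component of $F_n$, and $j_n$ is the charge or a component of the current. By Young's inequality, these errors are bounded by
$$\frac Cn\,\|F_n\|_{L^\infty_tL^2_x}\,\|\varrho_n\|_{L^{4/3}}\,\|j_n\|_{L^\infty_tL^{4/3}_x}\le Cn^{-1/4}.$$
Finally, up to extraction, $\mathbf T[f_n]+\mathbf T[F_n]$ converges in the sense of measures to $\mathbf T[f]+\mathbf T[F]+\mathfrak m$, where
$$\mathfrak m=\lim_{R\to\infty}\lim_{n\to\infty}\mathbf T[f_n\mathbf 1_{|p|>R}]+\lim_{n\to\infty}\mathbf T[F_n-F].$$
Each tensor on the right satisfies (1.4), and hence so does $\mathfrak m$. The initial tensors converge in $L^1$, so that there is no initial defect. Thus $(f,F)$ is a global weak solution. $\square$
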